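# Summable rational maps are density points of hyperbolic or Collet–Eckmann maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aspenberg proved that semi-hyperbolic rational maps have Lebesgue measure zero. We prove that, for almost every rational map, every Collet–Eckmann critical point has a dense orbit in the sphere. This contains his theorem. We then prove that every rational map satisfying the summability condition is a Lebesgue density point of hyperbolic maps if its Fatou set is non-empty, and of Collet–Eckmann maps with dense critical orbits otherwise. There is no assumption on the number, multiplicities or recurrence rates of the critical points.

## 1. Introduction

Let $d\ge2$. The space $\mathrm{Rat}_d$ of rational maps of degree $d$ has real dimension $4d+2$. Derivatives are measured in the spherical metric. A critical point $c$ of $f$, with $v=f(c)$, is called

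- *summable* if $\sum_{n\ge0}|Df^n(v)|^{-1}<\infty$;
- *Collet–Eckmann* (CE) if $|Df^n(v)|\ge Ce^{\gamma n}$ for some $C,\gamma>0$ and all $n$.

In both cases $c$ lies in the Julia set $J(f)$ and the orbit of $v$ contains no critical point.

The map $f$ is *summable* (respectively *CE*) if it has no parabolic cycle and all its critical points in $J(f)$ are summable (respectively CE). It is *semi-hyperbolic* if it is non-hyperbolic and has no parabolic cycle and no recurrent critical point in $J(f)$.

### Previous results

Aspenberg [A1] proved that semi-hyperbolic maps have measure zero, extending [AG]. In [A2] he showed that Misiurewicz maps with $J(f)\ne\hat{\mathbb C}$ are density points of hyperbolic maps, and suggested that almost every non-hyperbolic CE map has $J(f)=\hat{\mathbb C}$. The strongest later density results known to me are the following.

- Suppose that $f$ is CE and slowly recurrent, meaning that the critical orbits in $J(f)$ approach the critical set at most subexponentially fast. Then $f$ is a density point of CE maps if $J(f)=\hat{\mathbb C}$ (Aspenberg [A3]), and of hyperbolic maps otherwise (Aspenberg–Bylund–Cui [ABC1]). Density is taken among maps with the same critical multiplicities.
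- I understand that Lefèvre's thesis, which I have not seen, removes slow recurrence for CE maps with $J(f)=\hat{\mathbb C}$ and simple critical points.
- In the family $z^d+a$, every non-hyperbolic CE parameter is a density point of the complement of the connectedness locus [ABC2]; see also [R1, ALS]. One version of [ABC2] also treats rational CE maps with simple critical points, exactly one of which lies in $J(f)$.
- For real interval maps, Gao and Shen [GaS], extending Tsujii [T], proved that summable maps are density points of CE maps in transversal families.

### New results

**Theorem A.** *The set of $f\in\mathrm{Rat}_d$ having a CE critical point whose orbit is not dense in $\hat{\mathbb C}$ is a countable union of sets of Hausdorff dimension less than $4d+2$. In particular it has measure zero. It contains all semi-hyperbolic maps, and all non-hyperbolic CE maps with non-empty Fatou set.*

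Nothing is assumed about the other critical points. Theorem A contains the theorem of [A1] and confirms the suggestion in [A2]. The dimension bound cannot be uniform, because semi-hyperbolic maps have full Hausdorff dimension [AG].

Let $\mathcal H$ be the set of hyperbolic maps. Let $\mathcal E$ be the Borel set of maps all of whose critical points are CE and have dense orbits in $\hat{\mathbb C}$.

**Theorem B.** *Let $f\in\mathrm{Rat}_d$ be summable. If $J(f)\neq\hat{\mathbb C}$, then $f$ is a Lebesgue density point of $\mathcal H$ in $\mathrm{Rat}_d$. If $J(f)=\hat{\mathbb C}$, then $f$ is a Lebesgue density point of $\mathcal E$.*

**Corollary C.** *Almost every summable map is either hyperbolic, or CE with all critical orbits dense in the sphere.*

Compared with [A3, ABC1], Theorem B drops slow recurrence, replaces exponential growth by summability, and allows multiple critical points to split. Section 5 proves the same result in the space of polynomials and in the family $z^d+a$. Unlike Theorem A, Theorem B does not cover semi-hyperbolic maps that are not summable.

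We deduce Theorem B from a one-parameter statement. A tangent vector $u$ to $\mathrm{Rat}_d$ at $f$ is a holomorphic section of $f^*T\hat{\mathbb C}$. Every such section occurs, since both spaces have dimension $2d+1$. For a summable critical point $c$ put
$$L_c(u)=\sum_{n\ge0}Df^n(v)^{-1}u(f^n(c))\in T_v\hat{\mathbb C}.$$

**Theorem D.** *Let $(f_t)$ be a holomorphic one-parameter family in $\mathrm{Rat}_d$ with $f_0$ summable. Suppose that $L_c(\dot f_0)\ne0$ for every critical point $c\in J(f_0)$. Then $0$ is a density point of $\{t:f_t\in\mathcal H\}$ if $J(f_0)\ne\hat{\mathbb C}$, and of $\{t:f_t\in\mathcal E\}$ otherwise.*

### Sources of the methods

Proposition 3 is a variant of the transversality theorems of Levin [L] and Astorg [As]; see also [Av]. Its proof combines the usual quadratic differential with blow-ups of line fields in the style of McMullen and Shen. Lemma 4 uses Przytycki's shrinking neighbourhoods [P], as in [GrS, R2]. Propositions 9 and 10 are complex counterparts of real estimates in [S, GaS], proved here by induction on scales. Section 4 adapts the bound periods of [BC] and the strategy of [T, GaS].

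### Tools and conventions

Besides classical facts, including the classification of Fatou components, we use two results.

**Mañé's theorem [M].** A compact forward invariant subset of $J(f)$ is uniformly expanding if it contains no critical or parabolic point and misses the $\omega$-limit sets of all recurrent critical points.

**Mean porosity** ([KR]; see also [PR]). Let $Z\subset\mathbb R^m$ be bounded and let $p,n_0>0$. Suppose that for every $z\in Z$ and $n\ge n_0$, there are at least $n/3$ integers $k\in[1,n]$ for which $B(z,2^{-k})$ contains a ball of radius $p2^{-k}$ disjoint from $Z$. Then $\dim_H Z<m$.

Except in explicit coordinate computations, $|x-y|$ denotes spherical distance, with diameter $\pi$. We apply Koebe's theorems to inverse branches of iterates of $f$ on small spherical discs. The constants are uniform for the following reason. Fix two disjoint cycles of period at least two. A small disc misses one of them, and so do all its preimages. Thus each inverse branch omits a point at a definite distance from any prescribed point.

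If $c(t)$ is a holomorphically varying critical point of $f_t$ and $\xi_n(t)=f_t^{n+1}(c(t))$, the chain rule gives
$$\xi_n'(t)=Df_t^n(\xi_0(t))\sum_{j=0}^nDf_t^j(\xi_0(t))^{-1}\dot f_t\big(f_t^j(c(t))\big).\tag{1}$$

## 2. A single critical point

Let $(g_z)$ be a holomorphic family of rational maps over a ball in $\mathbb C^m$. Let $a(z)\in\hat{\mathbb C}$ be holomorphic, and put $F_n(z)=g_z^n(a(z))$.

**Lemma 1.** *Suppose that $\|DF_n(0)\|\ge e^{\gamma n}$ for all large $n$, where $\gamma>0$. There are a set $I\subset\mathbb N$ of lower density at least $1/2$ and integers $n_k\to\infty$ with the following property. Every infinite subset of $I$ has a subsequence along which $F_{n_k}(2^{-k}z)$ converges locally uniformly on the unit ball to a non-constant map.*

*Proof.* Put $\rho_n(r)=\sup_{|z|\le r}|F_n(z)-F_n(0)|$. Then $\rho_{n+1}(r)\le C(\rho_n(r)+r)$ for small $r$.

For large $k$, let $n_k$ be the largest $n$ such that $\rho_j(2^{-k})\le1$ for all $j\le n$. Cauchy's estimate gives $n_k\le Mk$ for some integer $M$. The sequence $n_k$ is non-decreasing and tends to infinity. Hence $I=\{k:n_{k+1}-n_k\le2M\}$ has lower density at least $1/2$.

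For $k\in I$,
$$1<\rho_{n_{k+1}+1}(2^{-k-1})\le C'\big(\rho_{n_k}(2^{-k-1})+2^{-k}\big).$$
The rescaled maps take values in discs of radius $1$, so they form a normal family. The inequality excludes constant limits. ∎

**Proposition 2.** *Let $Z$ be the set of $z$ such that $a(z)\in J(g_z)$, the orbit of $a(z)$ is not dense in $\hat{\mathbb C}$, and $\liminf\frac1n\log\|DF_n(z)\|>0$. Then $Z$ is a countable union of sets of Hausdorff dimension less than $2m$.*

*Proof.* Fix a disc $U$ from a countable base of $\hat{\mathbb C}$. Let $Z_U\subset Z$ consist of the parameters whose orbit misses $U$. Take a point of $Z_U$, say $0$, and apply Lemma 1. We claim that, for some $p>0$ and all large $k\in I$, the ball $B(0,2^{-k})$ contains a ball of radius $p2^{-k}$ disjoint from $Z_U$.

Otherwise there is a subsequence along which the largest such ball has radius $o(2^{-k})$, and along which $F_{n_k}(2^{-k}\cdot)$ converges to a non-constant map $G$. The image of $G$ is a neighbourhood of $G(0)\in J(g_0)$. So $g_0^j(G(w))\in U$ for some $j$ and $w$. Then $F_{n_k+j}(2^{-k}z)\in U$ for all $z$ in a fixed ball about $w$ and all large $k$ in the subsequence. This is a contradiction.

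Sort the points of $Z_U$ into countably many classes according to the constants $p$ and $n_0$, and apply the mean porosity theorem to each class. ∎

**Proposition 3.** *Let $c$ be a summable critical point of $f\in\mathrm{Rat}_d$, and put $v=f(c)$ and $v_n=f^n(v)$. Assume one of the following.*

1. *$c$ is CE.*
2. *There are a critical point $c'$ and times $n_k$ such that $v_{n_k}\to c'$, and the branch of $f^{-n_k}$ taking $v_{n_k}$ to $v$ extends to $B(v_{n_k},4|v_{n_k}-c'|)$.*

*Then $L_c\not\equiv0$.*

*Proof.* Suppose that $L_c\equiv0$. Choose a coordinate in which the orbit of $c$ avoids $\infty$, and put $a_n=1/(f^n)'(v)$. Summability means that $\sum|a_n|(1+|v_n|^2)<\infty$. Taking $u(w)=f'(w)w^j$ gives
$$\sum_na_nv_n^j=0\qquad(j=0,1,2).\tag{2}$$
Let $P$ be a cubic polynomial with simple roots. By (2),
$$\phi(z):=\sum_n\frac{a_n}{z-v_n}=\sum_n a_n\frac{P(v_n)}{P(z)(z-v_n)}.$$
The $n$-th term on the right has $L^1(\mathbb C)$-norm $O(|a_n|(1+|v_n|^2))$, so $\phi\in L^1(\mathbb C)$.

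For generic $z$, the poles cancel in
$$u_z(w)=\frac1{z-f(w)}-f'(w)\sum_{f(y)=z}\frac1{f'(y)^2(y-w)},$$
so $u_z$ is a holomorphic section of $f^*T\hat{\mathbb C}$. The equation $L_c(u_z)=0$ reads
$$\phi(z)=\sum_{f(y)=z}\frac{\phi(y)}{f'(y)^2}\quad\text{for a.e. }z.\tag{3}$$
Integrating absolute values shows that equality holds almost everywhere in the triangle inequality for (3). Write $G^*\phi=(\phi\circ G)(G')^2$. It follows, for $n=1$ and then for all $n$, that
$$(f^n)^*\phi/\phi\in[1,\infty)\quad\text{a.e. on }\{\phi\ne0\}.\tag{4}$$

*Finite orbit.* Suppose that $O=\{v_n\}$ is finite. Then $\phi$ is rational. Its residue $\alpha(y)=\sum_{v_n=y}a_n$ at $y\in O$ is a single term or a geometric series, so it is non-zero. By (2), $\#O\ge4$.

By (4) the rational function $f^*\phi/\phi$ is constant, and by (3) the constant is $d$. Thus $\alpha(y)/f'(y)=\alpha(f(y))/d$ for $y\in O$. On the other hand, for $y'\in O\setminus\{v\}$ the definition of $\alpha$ gives
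$$\alpha(y')=\sum_{y\in O,\ f(y)=y'}\alpha(y)/f'(y).$$
So each such $y'$ has $d$ preimages in $O$. Hence $\#O\ge2(\#O-1)$, a contradiction.

*Infinite orbit.* Now the $v_n$ are distinct. By dominated convergence, for each $n$,
$$s\,\phi(v_n+s\zeta)\to a_n/\zeta\quad\text{in }L^1_{\rm loc}\text{ as }s\downarrow0.\tag{5}$$
Write $\operatorname{sgn}w=w/|w|$, with $\operatorname{sgn}0=0$.

In case 1, apply Lemma 1 with $g_z=f$ and $a(z)=v+z$. Along a subsequence, $G_k(\zeta)=f^{n_k}(v+2^{-k}\zeta)$ converges to a non-constant map $G$. By (4) and (5), $\operatorname{sgn}G_k^*\phi\to\operatorname{sgn}(1/\zeta)$ locally in measure. By Lusin's theorem the limit is also $\operatorname{sgn}G^*\phi$.

Therefore, near each point of a punctured neighbourhood of $G(0)$, the function $\operatorname{sgn}\phi$ agrees almost everywhere with a continuous function. That punctured neighbourhood contains some $v_{n_k}$, which contradicts (5).

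In case 2, choose a local conformal map $\chi$ with $\chi(0)=c'$ and $f(\chi(\omega\zeta))=f(\chi(\zeta))$ for a root of unity $\omega\ne1$. Put $\chi_k(\zeta)=\chi(\lambda_k\zeta)$, with $\lambda_k$ chosen so that $\chi_k(1/2)=v_{n_k}$. For large $k$, the map $\psi_k=f^{-n_k}\circ\chi_k$ is univalent on the unit disc, $\psi_k(1/2)=v$, and $s_k=|\psi_k'(1/2)|\to0$.

By Koebe's theorem, a subsequence of $(\psi_k-v)/s_k$ converges to a univalent function $H$ with $H(1/2)=0$. Since $f\circ\chi_k=f^{n_k+1}\circ\psi_k$, (4) and (5) give
$$\operatorname{sgn}(f\circ\chi_k)^*\phi\to\nu:=\operatorname{sgn}\big((H')^2/H\big)$$
locally in measure. Hence $\omega^2\nu(\omega\zeta)=\nu(\zeta)$. But $\nu$ is continuous at $\omega/2$ and has no limit at $1/2$, a contradiction. ∎

**Proof of Theorem A.** Maps with a multiple critical point form a proper algebraic subset. Cover its complement by countably many balls on which the critical points vary holomorphically. At a parameter where one of them is CE, (1) and Proposition 3 show that the parameter derivative of its orbit grows exponentially. Proposition 2 gives the first assertion.

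Now let $f$ be non-hyperbolic without parabolic cycles. By Mañé's theorem, $J(f)$ contains a critical point. If $f$ is CE and $J(f)\neq\hat{\mathbb C}$, this point is CE and its orbit is not dense.

If $f$ is semi-hyperbolic, the relation $c'\in\overline{\{f^n(c):n\ge1\}}$ is transitive and irreflexive on the critical points in $J(f)$. So for one of them, $c$, this closure contains no critical point. Its orbit is not dense, and $c$ is CE by Mañé's theorem. This last observation is from [A1]. ∎

## 3. Expansion near a summable map

Fix a summable map $f$, and let $\mathcal C$ be its set of critical points in $J=J(f)$. We assume $\mathcal C\ne\emptyset$, since otherwise $f$ is hyperbolic. Unless stated otherwise, constants $C$ and those implied by $\lesssim$ and $\asymp$ depend only on $f$. We write $\|g-\tilde g\|$ for distance in an affine coefficient chart at $f$.

Let $\ell_c$ be the local degree at $c$, and put
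$$\ell=\max_{c\in\mathcal C}\ell_c,\qquad h(x)=\min_{c\in\mathcal C}|x-c|^{\ell_c},\qquad V_\delta=\{h<\delta\},\qquad b_k=\max_{v\in f(\mathcal C)}|Df^k(v)|^{-1}.$$
Thus $\sum b_k<\infty$. Fix $C_0$ such that $\operatorname{dist}(g(x),f(\mathcal C))\le C_0\delta$ whenever $\delta$ is small, $h(x)\le2\delta$ and $\|g-f\|\le\delta$.

Let $\Delta_g(x)$ be the distance from $x$ to the critical set of $g$. For an orbit $x_j=g^j(x_0)$ write
$$D_j=|Dg^j(x_0)|,\qquad \Delta_j=\Delta_g(x_j),\qquad A_n=\sum_{j<n}D_j/\Delta_j.$$

We call $x_0,\dots,x_n$, where $n\ge0$, a **$\delta$-passage to $c\in\mathcal C$** if $h(x_j)\ge\delta$ for $j<n$ and $|x_n-c|^{\ell_c}\le2\delta$. The passage is **based** if $\operatorname{dist}(x_0,f(\mathcal C))\le C_0\delta$.

### 3.1 The unperturbed map

**Lemma 4.** *Let $x_0,\dots,x_n$ be an $f$-orbit with $h(x_j)\ge\delta$ for $j<n$. The branch of $f^{-n}$ taking $x_n$ to $x_0$ exists on $B(x_n,\rho)$ in each of the following cases.*

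(a) *$x_n\in J$, and $\rho$ is small in terms of $\delta$.*

(b) *The orbit is a $\delta$-passage to $c$, $\rho=M\delta^{1/\ell_c}$ with $M\ge2$, and $\delta$ is small in terms of $M$.*

*Proof.* There are no parabolic cycles, so the orbits of the critical points in the Fatou set stay at a positive distance from $J$. In both cases we may assume that they miss $B(x_n,2\rho)$. In particular $x_0,\dots,x_{n-1}$ are not critical. Choose $\omega_k>0$, depending only on $f$, with $\sum_{k\ge0}\omega_k\le1$ and $b_{k+1}/\omega_k\to0$.

Let $\psi_k$ be the branch of $f^{-k}$ taking $x_n$ to $x_{n-k}$. Let $\rho_k\le2\rho$ be the largest radius such that $\psi_k$ is holomorphic on $B(x_n,\rho_k)$. Suppose that $\rho_n<\rho$. Since $\rho_0=2\rho$, we have $\rho_k-\rho_{k+1}>\omega_k\rho$ for some $k<n$.

Since $\psi_{k+1}$ extends no further, it tends to a critical point $c'$ along some radius $\Gamma$ of $B(x_n,\rho_{k+1})$. The endpoint of $\Gamma$ is $f^k(v)$, where $v=f(c')$, so $c'\in\mathcal C$. Koebe's growth theorem for $\psi_k$, based at this endpoint, gives
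$$\psi_k(\Gamma)\subset B(v,\sigma),\qquad\sigma=\frac{C\rho}{\omega_k|Df^k(v)|}.$$
Thus $x_{n-k-1}$ lies in the component of $f^{-1}(B(v,\sigma))$ containing $c'$. Therefore $\delta\le h(x_{n-k-1})\lesssim\sigma$.

As $b_k\lesssim b_{k+1}$, this gives $\delta\lesssim\rho$, which proves (a).

In case (b), $f^k(v)\in B(c,3\rho)$. This forces $k\to\infty$ as $\delta\to0$, and gives $|Df^{k+1}(v)|\lesssim\rho^{\ell_c-1}|Df^k(v)|$. Hence $\delta\lesssim M^{\ell_c}\delta\, b_{k+1}/\omega_k$, which is false for small $\delta$. ∎

**Lemma 5.** *Given $\Lambda$, for all small $\delta$ every based $\delta$-passage of $f$ to $c$ satisfies $D_n>\Lambda\delta^{1/\ell_c-1}$.*

*Proof.* Choose $v\in f(\mathcal C)$ with $|x_0-v|\le C_0\delta$, and put $\rho=M\delta^{1/\ell_c}$. By Lemma 4 the inverse branch $\psi$ exists on $B(x_n,2\rho)$.

If $v\notin\psi(B(x_n,\rho))$, the one-quarter theorem gives $\rho/D_n\lesssim\delta$. This suffices when $M$ is large in terms of $\Lambda$.

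Otherwise $f^n(v)\in B(c,2\rho)$, so $n\to\infty$ as $\delta\to0$. The distortion theorem gives $D_n\asymp|Df^n(v)|\gtrsim\rho^{1-\ell_c}/b_{n+1}$, which suffices for small $\delta$. ∎

**Lemma 6.** *There is a compact subset $T$ of the Fatou set, whose interior contains all attracting cycles and all critical points outside $J$, with the following properties.*

- *For $g$ near $f$, we have $g(T)\subset T$, and $T$ lies in attracting basins of $g$.*
- *For each small $\delta$ there are $C_\delta,\gamma_\delta>0$ and a neighbourhood of $f$ in which $D_n\ge C_\delta e^{\gamma_\delta n}$ whenever $x_0,\dots,x_{n-1}\notin V_\delta\cup T$.*

*Proof.* Let $K_\delta$ be the set of points of $J$ whose orbits avoid $V_\delta$. Then $\min_{K_\delta}|Df^n|\to\infty$. Otherwise, by Lemma 4(a) and the one-quarter theorem, arbitrarily high iterates would map discs of a fixed radius centred on $J$ into small discs. This is impossible, since such images eventually contain $J$. So $K_\delta$ is uniformly expanding.

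Suppose that there is a cycle of rotation domains. It contains cycles $\Gamma$ of invariant curves lying in arbitrarily small neighbourhoods of $J$, and on each $\Gamma$ the derivatives of the iterates are bounded. If $\delta=\min_\Gamma h$ were small, an orbit in $\Gamma$ would visit $V_{2\delta}$ infinitely often. By Lemma 5 its derivative would at least double from just after one visit to just after the next, which is impossible. So $h\ge\delta$ on all these $\Gamma$ for a fixed $\delta>0$. As they approach $J$ they then accumulate only on $K_\delta$, contradicting its expansion.

Thus the Fatou set consists of attracting basins. Take a small compact neighbourhood $T_0$ of the attracting cycles with $f(T_0)\subset\operatorname{int}T_0$, and let $T=f^{-m}(T_0)$ with $m$ large. If $J=\hat{\mathbb C}$, then $T=\emptyset$. The first property follows.

The compact set $Y=\hat{\mathbb C}\setminus(V_\delta\cup\operatorname{int}T)$ contains no critical point, and the points staying in $Y$ forever form $K_\delta$. By compactness there are $N\le N'$ such that, for $g$ near $f$, we have $|Dg^N|\ge2$ at all points staying in $Y$ for $N'$ steps. This gives the second property. ∎

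### 3.2 Distortion

For $g$ near $f$, the function $|Dg(x)|$ is the product of the chordal distances from $x$ to the $2d-2$ critical points, times a factor whose logarithm is uniformly bounded and Lipschitz. This gives the following facts.

**(P1)** If $|x-y|\le\frac34\Delta_g(x)$, then $\big|\log(|Dg(y)|/|Dg(x)|)\big|\lesssim|x-y|/\Delta_g(x)$.

**(P2)** If $c^*$ is a critical point of $g$ nearest to $x$, then $|g(x)-g(c^*)|\lesssim\Delta_g(x)|Dg(x)|$. Near $c\in\mathcal C$ we have $|Dg(x)|\gtrsim\Delta_g(x)^{\ell_c-1}$.

**(P3)** Let $\|g-f\|\le\delta$ with $\delta$ small. The critical points of $g$ near $c$ are at distance $O(\delta^{1/(\ell_c-1)})=o(\delta^{1/\ell_c})$ from $c$. Hence $\Delta_g\asymp\Delta_f$ outside $V_\delta\cup T$. If $\delta\le|x-c|^{\ell_c}\le2\delta$, then $\Delta_g(x)\asymp\delta^{1/\ell_c}$ and $|Dg(x)|\asymp\delta^{1-1/\ell_c}$.

**Lemma 7.** *There is $\theta>0$ with the following property. Let $g,\tilde g$ be near $f$, with orbits $x_j,y_j$, and mark quantities for the second orbit by tildes. Suppose that*
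$$|x_0-y_0|+\|g-\tilde g\|\sum_{j=1}^nD_j^{-1}\le\zeta,\qquad\zeta A_n\le\theta.$$
*Then $|x_j-y_j|\lesssim\zeta D_j$ and $\frac12\le\tilde D_j/D_j\le2$ for $j\le n$, and $\tilde A_n\le4A_n$.*

*Proof.* Put $\sigma=\|g-\tilde g\|$ and $d_j=|x_j-y_j|$. As long as $d_j\le\Delta_j/4$, (P1) gives
$$\frac{d_{j+1}}{D_{j+1}}\le e^{Cd_j/\Delta_j}\frac{d_j}{D_j}+\frac{C\sigma}{D_{j+1}}.$$
For small $\theta$, induction yields $d_j\le2C\zeta D_j$ for $j\le n$, and $\sum_{j<n}d_j/\Delta_j\le2C\theta$. Moreover,
$$\sum_{j<n}\frac{\sigma}{|Dg(x_j)|}=\sigma\sum_{j<n}\frac{D_j}{D_{j+1}}\le\zeta\max_{j<n}D_j\le\pi\theta.$$
Since $\big||D\tilde g|-|Dg|\big|\lesssim\sigma$, these two bounds and (P1) give $|\log(\tilde D_j/D_j)|\lesssim\theta$. They also show that $\tilde g$ has no critical point in $B(x_j,\frac34\Delta_j)$ for $j<n$. So $\tilde\Delta_j\ge\Delta_j/2$, and the last assertion follows. ∎

We call a $g$-orbit $x_0,\dots,x_n$ a **$\delta$-segment** if $|x_0-v|\le C_0\delta$ for some $v\in f(\mathcal C)$ and $x_j\notin V_\delta\cup T$ for $j<n$. Passages avoid $T$, because $g(T)\subset T$. So based passages are segments.

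**Lemma 8.** *There is $\theta_0>0$ such that, for small $\delta$ and $\|g-f\|\le\delta$, every $\delta$-segment with $A_n\le\theta_0/\delta$ satisfies*
$$D_n\ge\tfrac12|Df^n(v)|,\qquad|x_n-f^n(v)|\lesssim\delta D_n.$$

*Proof.* Mark quantities for the $f$-orbit of $v$ by a superscript $v$. We use this orbit as the first orbit in Lemma 7. By summability we may take $\zeta=C\delta$. Let $m\le n$ be maximal with $\zeta A^v_m\le\theta$. If $m=n$ we are done.

Otherwise, for $j\le m$, Lemma 7 and (P3) give $D_j\ge D_j^v/2$ and $\Delta_j\lesssim\Delta_j^v+\delta D_j^v$. Hence
$$A_n\gtrsim\sum_{j\le m}\min(D_j^v/\Delta_j^v,1/\delta)\ge\min(A^v_{m+1},1/\delta)\gtrsim1/\delta.$$
This is excluded if $\theta_0$ is small. ∎

### 3.3 Estimates down to the size of the perturbation

A number is *dyadic* if it is an integer power of $2$.

**Proposition 9.** *Given $\Lambda$, the following hold for all small dyadic $\delta$ and all $g$ with $\|g-f\|\le\delta$.*

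(a) *Every based $\delta$-passage to $c$ satisfies $D_n>\Lambda\delta^{1/\ell_c-1}$.*

(b) *Every $\delta$-passage to $c$ satisfies $A_n\le D_n\delta^{-1/\ell_c}$.*

(c) *There are $C',\gamma>0$, depending on $g$ and $\delta$, such that $D_n\ge C'e^{\gamma n}$ whenever $x_0,\dots,x_{n-1}\notin V_\delta\cup T$.*

*Proof.* We may take $\Lambda$ large. Denote statement (a) by $(\mathrm E_\delta)$. Let $a(\delta)$ be the supremum of $A_n\delta^{1/\ell_c}/D_n$ over all $\delta$-passages of $g$.

*Step 1: a recursion for $a(\delta)$.* Put $\kappa=2^{-1/(2\ell)}$. We claim that if $\|g-f\|\le\delta$ and $(\mathrm E_{2\delta})$ holds, then
$$a(\delta)\le\kappa\,a(2\delta)+C/\Lambda.\tag{6}$$

Given a $\delta$-passage, let $n_1<\dots<n_m=n$ be the times at which $h\le2\delta$. Let $c_i\in\mathcal C$ be the point near $x_{n_i}$, and put $n_0=-1$ and $U_i=D_{n_i}\delta^{-1/\ell_{c_i}}$. Each piece $x_{n_{i-1}+1},\dots,x_{n_i}$ is a $2\delta$-passage, and it is based if $i\ge2$. By $(\mathrm E_{2\delta})$ and (P3), $U_{i+1}\gtrsim\Lambda U_i$. Hence $\sum_{i<m}U_i\lesssim U_m/\Lambda$.

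The times strictly between $n_{i-1}$ and $n_i$ contribute at most $2^{-1/\ell}a(2\delta)U_i$ to $A_n$. Each time $n_i$ with $i<m$ contributes $O(U_i)$. So $a(\delta)\le2^{-1/\ell}(1+C/\Lambda)a(2\delta)+C/\Lambda$, which proves (6).

*Step 2: the initial scales.* Choose a dyadic $\delta_0$ such that Lemma 5 applies at all scales at most $\delta_0$. By Lemma 6, $a(\delta_0)$ is bounded by some $a_0$, uniformly for $g$ near $f$. Choose $\delta_1=2^{-m}\delta_0$ with $\kappa^ma_0\le1/\Lambda$. By (6), for dyadic $\delta\in[\|g-f\|,\delta_1]$,
$$a(\delta)\le C_1/\Lambda\quad\text{if }(\mathrm E_{\delta'})\text{ holds for all dyadic }\delta'\in(\delta,\delta_0].\tag{7}$$
Here $C_1$ does not depend on $\Lambda$. Fix a dyadic $M>1$ with $C_1M^{-1/\ell}\le\theta_0$. It is also independent of $\Lambda$.

Take a dyadic $\delta_2\le\delta_1/M$, small in terms of $\Lambda$. For $g$ close enough to $f$, $(\mathrm E_\delta)$ holds at the finitely many dyadic scales in $[\delta_2,\delta_0]$. Indeed, Lemma 6 bounds the length of a counterexample, and a limit of counterexamples as $g\to f$ would contradict Lemma 5.

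*Step 3: induction on the scale.* Let $\delta$ be dyadic with $\|g-f\|\le\delta<\delta_2$. Assume $(\mathrm E_{\delta'})$ for all dyadic $\delta'\in(\delta,\delta_0]$. Suppose that $(\mathrm E_\delta)$ fails, and take a shortest counterexample. It satisfies $D_n\le\Lambda\delta^{1/\ell_c-1}$.

Suppose first that $\min_{j<n}h(x_j)<M\delta$. Let $j$ attain the minimum, and choose a dyadic $\delta'$ with $\delta'\le h(x_j)<2\delta'$. Then $\delta\le\delta'<M\delta$. Both $x_0,\dots,x_j$ and $x_{j+1},\dots,x_n$ are based $\delta'$-passages shorter than the counterexample, so both satisfy the inequality in $(\mathrm E_{\delta'})$. By (P3),
$$D_n\gtrsim\Lambda^2(\delta')^{1/\ell_c-1}\ge\Lambda^2M^{-1}\delta^{1/\ell_c-1}.$$
This is a contradiction for large $\Lambda$.

Otherwise the orbit is an $M\delta$-passage, and (7) gives
$$A_n\le(C_1/\Lambda)(M\delta)^{-1/\ell_c}D_n\le\theta_0/\delta.$$
By Lemma 8, $|f^n(v)-c|\lesssim\Lambda\delta^{1/\ell_c}$ and $|Df^n(v)|\le2\Lambda\delta^{1/\ell_c-1}$. Hence $|Df^{n+1}(v)|\lesssim\Lambda^{\ell}$, which bounds $n$ in terms of $\Lambda$. Since $f^n(v)\ne c$, the bound on $|f^n(v)-c|$ is then false if $\delta_2$ is small enough. This proves (a), and (b) follows from (7).

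*Step 4: proof of (c).* Use downward induction on the dyadic scale, starting from Lemma 6 at $\delta_0$. Cut an orbit avoiding $V_\delta\cup T$ just after each visit to $V_{2\delta}$. A block of length $m$ between two cuts has derivative at least $2$, by $(\mathrm E_\delta)$ and (P3). Every block, including the first and last, has derivative at least $C''e^{\gamma m}$, by the statement at scale $2\delta$. Since $\max(2,C''e^{\gamma m})\ge e^{\gamma'm}$ for some $\gamma'>0$, (c) follows. ∎

**Proposition 10.** *There is a constant $W$, and for each $\beta>0$ there is $N$, such that for all small dyadic $\delta$ and $\|g-f\|\le\delta$, every $\delta$-segment satisfies*
$$\sum_{j=0}^nD_j^{-1}\le W,\qquad\sum_{N<j\le n}D_j^{-1}\le\beta.$$

*Proof.* Let $\rho\ge\delta$ be small and dyadic. If $j<n$ and $h(x_j)<\rho$, let $\delta_j$ be the dyadic number with $\delta_j\le h(x_j)<2\delta_j$. Call such a $j$ a *record* if $h(x_i)\ge\delta_j$ for all $i<j$. We first show that
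$$\sum_{j\text{ record}}D_{j+1}^{-1}\le\beta(\rho),\qquad\text{where }\beta(\rho)\to0\text{ as }\rho\to0,\tag{8}$$
uniformly in $g$, $\delta$ and the segment.

Proposition 9 applies at all scales at most $\rho$, with some $\Lambda=\Lambda(\rho)\to\infty$. At a record $j$, the orbit $x_0,\dots,x_j$ is a based $\delta_j$-passage. So $D_{j+1}\gtrsim\Lambda$ and $A_{j+1}\lesssim D_{j+1}/\delta_j$. By Lemma 8, either $D_{j+1}^{-1}\le2b_{j+1}$, or $A_{j+1}>\theta_0/\delta$. In the second case
$$D_{j+1}^{-1}\lesssim\min(\delta/\delta_j,1/\Lambda)\le(\delta/\delta_j)^{1/2}\Lambda^{-1/2}.$$

Between successive records with the same $\delta_j$, the number $D_{j+1}$ at least doubles, by Proposition 9(a). So, up to a factor $2$, it suffices to sum over the first record at each dyadic scale $\delta_j\ge\delta$. By continuity, every record is at least some $j(\rho)$, where $j(\rho)\to\infty$. The sum in (8) is therefore $O\big(\sum_{j>j(\rho)}b_j+\Lambda^{-1/2}\big)$, as required.

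Up to the first record, or up to $n$ if there is none, Lemma 6 gives $D_i\ge C_\rho e^{\gamma_\rho i}$, provided $g$ is close to $f$ in terms of $\rho$. The piece from just after a record $j$ through the next record, or through $n$, is a shorter $\delta_j$-segment.

Fix $\rho$ with $\beta(\rho)\le1/2$, and put $W=2\sum_{i\ge0}C_\rho^{-1}e^{-\gamma_\rho i}$. Induct on $n$, simultaneously for all dyadic $\delta\in[\|g-f\|,\rho]$. This gives
$$\sum_{j\le n}D_j^{-1}\le W/2+W\beta(\rho)\le W.$$

For the second assertion, use the same decomposition with a smaller $\rho$ satisfying $W\beta(\rho)\le\beta/2$. Then choose $N$ with $\sum_{i>N}C_\rho^{-1}e^{-\gamma_\rho i}\le\beta/2$. ∎

## 4. Proof of Theorem D

Put $f=f_0$, and rescale $t$ so that $\|f_t-f_{t'}\|\le|t-t'|$ near $0$. Constants may now depend on the family. Put
$$\tau=\frac1{10\ell},\qquad\eta=\frac\tau8.$$
We choose a large integer $K$, then $\Lambda$ large in terms of $K$, and then any sufficiently small dyadic $\epsilon$. Implied constants do not depend on $K$, $\Lambda$ or $\epsilon$.

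Let $S$ be a square of side $\theta_1\epsilon$ meeting the annulus $\{\epsilon/4\le|t|\le\epsilon/2\}$. The constant $\theta_1\le1/100$ depends only on the family and is fixed in Lemma 12.

The critical points of $f_t$ form an analytic curve that is unramified over a small punctured disc about $0$. So on the disc of radius $\epsilon/8$ concentric with $S$, those near $\mathcal C$ are given by holomorphic functions $c^*(t)$. The others lie in $T$. By (P3) and Cauchy's estimate, a branch near $c$ satisfies, on the concentric disc of radius $\epsilon/10$,
$$|c^*(t)-c|\le\tfrac12\epsilon^{1/\ell_c},\qquad|dc^*/dt|\lesssim\epsilon^{1/\ell_c-1}.\tag{9}$$

### 4.1 Returns

Fix $t\in S$ and a branch $c^*$. Put $g=f_t$ and $x_n=\xi_n(t)=g^{n+1}(c^*(t))$, and set
$$B_n=1+\epsilon A_n.$$
The *returns* are the times $s_1<s_2<\cdots$ at which $x_n\in V_\epsilon$. Put $s_0=-1$. If $x_{s_k}$ is near $c$, write $r=\epsilon^{1/\ell_c}$ and define
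$$R_k=\frac{\epsilon D_{s_k}}r,\qquad q_k=\log\frac{2r}{\Delta_{s_k}}\in(0,\infty],\qquad Q_k=q_1+\dots+q_k,$$
$$E_k=B_{s_k+1}-B_{s_k}=\tfrac12R_ke^{q_k},\qquad p_k=\log\frac{B_{s_k+1}}{B_{s_k}}.$$
We call $q_k$ the *depth* of the return. The return $s_k$ is **good** if $Q_k\le\tau\log R_k$. It is **admissible** if all earlier returns of the same orbit are good. We use these quantities only at admissible returns.

Each piece $x_{s_{k-1}+1},\dots,x_{s_k}$ is a based $\epsilon$-passage. By Proposition 9 and (P2),
$$R_k\ge\Lambda D_{s_{k-1}+1},\qquad B_{s_k}-B_{s_{k-1}+1}\le R_k,\qquad D_{s_k+1}\gtrsim R_ke^{-(\ell-1)q_k}.\tag{10}$$
In particular $R_1\ge\Lambda$ and $R_{k+1}\ge\Lambda^{1/2}e^{-(\ell-1)q_k}R_k$. So $\log R_k\ge\frac k2\log\Lambda-\ell Q_k$, and a good return has $R_k\ge\Lambda^{k/3}$. Using (10) again,
$$D_{s_k+1}\ge R_k^{3/4}\ge\Lambda^{k/4}\ \text{ if }s_k\text{ is good},\qquad R_k\ge\Lambda^{k/4}\ \text{ if }s_k\text{ is admissible}.\tag{11}$$
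Also $R_ie^{q_i}\le2^{i-k}R_ke^{\ell Q_k}$ for $i\le k$. Therefore
$$B_{s_k+1}\le1+\sum_{i\le k}(R_i+E_i)\le6R_ke^{\ell Q_k}.\tag{12}$$

Suppose that before time $n$ the orbit avoids $T$ and all its returns are good. Cut it into $\epsilon$-segments. By Proposition 10 and (11),
$$\sum_{s_1<j\le n}D_j^{-1}\le W\sum_{i\ge1}\Lambda^{-i/4}.$$
Apply Proposition 10 to the first segment, with $\beta$ small compared with $\min_c|L_c(\dot f_0)|$. We obtain a large $N$, depending only on the family, such that the terms with $j>N$ in the sum in (1) are negligible compared with $L_c(\dot f_0)$. The terms with $j\le N$ converge to those of $L_c(\dot f_0)$ as $\epsilon\to0$. Hence
$$\sum_{j\le n}D_j^{-1}\le2W,\qquad\text{and}\qquad|\xi_n'(t)|\asymp D_n\ \text{ if }n\ge N.\tag{13}$$
For small $\epsilon$ we have $s_1>N$. So (13) holds at every admissible return.

### 4.2 Depths are controlled by the jumps of $B_n$

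**Lemma 11.** *Suppose that $q_k<\infty$, and that for every branch $c^*$ all returns of its $g$-orbit at times less than $s_k$ are good. Then*
$$Q_k\le2(p_1+\dots+p_k)+Ck.$$

*Proof.* Fix a small constant $\theta_2\le1/6$. Declare the index $1$ *free*. If $i$ is free, the next free index is the least $j\in(i,k]$ with $E_j>\theta_2^{\,j-i}E_i$. The remaining indices are *bound*.

Let $i$ be free. Let $j$ be the next free index, or $j=k$ if there is none. For $i<m\le j$ put
$$H_m=\log(E_i/R_m),\qquad\mu_m=\min(q_m,H_m).$$
If $m$ is bound, then $\mu_m=q_m$. If $j$ is a later free index, then $\mu_j\ge H_j-C(j-i)$. Since $R_m\le2E_m$ for every $m$, (10) gives
$$B_{s_m}-B_{s_i+1}\le R_m+6\theta_2E_i\qquad(i<m\le j).\tag{14}$$

Writing $\mu^+=\max(\mu,0)$, we claim that
$$\sum_{i<m\le j}\mu_m^+\le\tau\ell q_i+C(j-i).\tag{15}$$
Call $m\in(i,j]$ *deep* if $\mu_m\ge H$, where $H$ is a large constant. The other indices contribute at most $H(j-i)$. So we may assume that there is a last deep index $m'$.

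Let $y_0,y_1,\dots$ be the $g$-orbit of the image of the critical point nearest to $x_{s_i}$. By (P2),
$$|x_{s_i+1}-y_0|\le\zeta:=C\epsilon D_{s_i+1}/E_i.$$
The sum $A$ for the orbit $x_{s_i+1},\dots,x_{s_{m'}}$ equals $(B_{s_{m'}}-B_{s_i+1})/(\epsilon D_{s_i+1})$. By (14), $\zeta A\lesssim e^{-H}+\theta_2$. So Lemma 7 applies, with $\tilde g=g$.

For each deep $m$, let $n=s_m-s_i-1$ and let $r$ be the radius belonging to the return $s_m$. Lemma 7 gives
$$|y_n-x_{s_m}|\lesssim\epsilon D_{s_m}/E_i=re^{-H_m}.$$
So $y_n$ is within $Cre^{-\mu_m}$ of the critical point nearest to $x_{s_m}$. By (9), for large $H$ the time $n$ is a return of the orbit $y$, with depth at least $\mu_m-C$.

The return of $y$ corresponding to $m'$ occurs before time $s_k$, so it is good. By Lemma 7 and (10), its value of $R$ is at most
$$2R_{m'}/D_{s_i+1}\le2E_i/D_{s_i+1}\lesssim e^{\ell q_i}.$$
Therefore $\sum_{m\text{ deep}}(\mu_m-C)\le\tau(\ell q_i+C)$, which proves (15).

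Summing (15) over the free indices gives
$$\sum_{m\text{ bound}}q_m+\sum_{j>1\text{ free}}H_j^+\le\tau\ell Q_k+Ck.\tag{16}$$

To bound the depths at free indices, put $e_i=\log(B_{s_i+1}/E_i)\ge0$. By definition,
$$q_j+e_j=p_j+\log(2B_{s_j}/R_j).$$
For $j=1$, (10) shows that this is at most $p_1+\log4$. For consecutive free indices $i<j$, (14) gives $B_{s_j}\le2B_{s_i+1}+R_j$. Hence
$$q_j+e_j\le p_j+e_i+H_j^++\log6.$$
The terms $e_i$ telescope, so
$$\sum_{j\text{ free}}q_j\le\sum_{j\le k}p_j+\sum_{j>1\text{ free}}H_j^++Ck.$$
Add (16) and use $\tau\ell=1/10$. ∎

### 4.3 Large jumps are rare

Divide $S$ into $K^{2m}$ equal squares, called the squares of generation $m$. Say that $t\in S$ **skips** an integer $m\ge0$ if, for some branch $c^*$, there is an admissible return $n$ with
$$B_n\le K^m,\qquad K^{m+1}\le B_{n+1}\le\infty.$$

**Lemma 12.** *If $\theta_1$ is small enough, there is a constant $C_2$ such that, in each square of generation $m$, the parameters that skip $m$ meet at most $C_2$ squares of generation $m+1$.*

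*Proof.* Sort these parameters into boundedly many classes, according to the branch $c^*$ and the branch $c^{**}$ nearest to $\xi_n(t)$. Take $t$ in one class, with return $n$. Then $A_n\le K^m/\epsilon$.

Put $\varrho=\theta_3\epsilon K^{-m}$, where $\theta_3\le1/100$ is a small constant. By (1), $|\xi_0'|\lesssim1$. So (13) and Lemma 7 give, for $|t'-t|\le\varrho$,
$$|\xi_n(t')-\xi_n(t)|\lesssim\varrho D_n(t),\qquad D_n(t')\le2D_n(t),\qquad B_n(t')\le4B_n(t).$$
Since $D_n\lesssim A_n$, we have $\varrho D_n(t)\lesssim\theta_3$. So we can form $F=\xi_n-c^{**}$ in a fixed chart about the relevant point $c\in\mathcal C$.

By (11), $D_n(t)\ge\Lambda^{1/4}\epsilon^{1/\ell_c-1}$. Together with (9) and (13), this gives $|F'(t)|\asymp D_n(t)$, and $|F-F(t)|\lesssim\varrho D_n(t)$ on the disc of radius $\varrho$ about $t$. If $\theta_1/\theta_3$ is small enough, Cauchy's estimate yields
$$|F(t')-F(t)|\gtrsim D_n(t)|t'-t|\tag{17}$$
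throughout the square of generation $m$ containing $t$.

Let $t'$ be in the same square and class, with return $n'$. Since $B_n(t')\le4K^m<K^{m+1}$, we have $n'\ge n$. By symmetry $n'=n$. At both parameters,
$$\epsilon D_n/\Delta_n=B_{n+1}-B_n\ge K^{m+1}/2.$$
Hence $|F(t)|+|F(t')|\lesssim\epsilon K^{-m-1}D_n(t)$. By (17), $|t-t'|\lesssim\epsilon K^{-m-1}$. So each class meets boundedly many squares of generation $m+1$. ∎

By Lemma 12, the parameters that skip $s$ prescribed integers have outer measure at most $(C_2K^{-2})^s|S|$.

Let $X$ be the set of $t\in S$ that, for some $M\ge1$, skip more than $\eta M$ of the integers $0,\dots,M-1$. Its outer measure satisfies
$$\frac{|X|}{|S|}\le\sum_{M\ge1}2^M(C_2K^{-2})^{\eta M},\tag{18}$$
and the right side tends to $0$ as $K\to\infty$.

### 4.4 The remaining parameters

Let $t\in S\setminus X$.

*All returns are good.* Otherwise take a return $s_k$ that is not good, with the least time among all branches. It is admissible. We have $q_k<\infty$, since otherwise $t$ would skip all large integers.

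Each return $s_i$ with $i\le k$ makes $t$ skip at least $p_i/\log K-2$ integers. These integers are distinct for distinct $i$, and they are all less than $\lfloor\log_KB_{s_k+1}\rfloor$. Since $t\notin X$,
$$\sum_{i\le k}p_i\le\eta\log B_{s_k+1}+2k\log K.$$
Lemma 11 and (12) now give
$$Q_k\le2\eta(\log R_k+\ell Q_k)+Ck\log K.$$
We have $2\eta\ell\le1/2$, and $k\le4\log R_k/\log\Lambda$ by (11). Therefore
$$Q_k\le\Big(\frac\tau2+C\frac{\log K}{\log\Lambda}\Big)\log R_k\le\tau\log R_k,$$
because $\Lambda$ is large in terms of $K$. So $s_k$ is good, a contradiction.

*Every critical point whose orbit avoids $T$ is CE.* If there are finitely many returns, this follows from Proposition 9(c). Otherwise Proposition 9(a) and (c) give $\gamma'>0$, depending on $t$, such that
$$R_k/D_{s_{k-1}+1}\ge\Lambda^{1/2}e^{\gamma'(s_k-s_{k-1})}.$$
By (10), $\log R_k\ge\gamma's_k-\ell Q_k$. Since the returns are good, $\log R_k\ge\gamma's_k/2$. By (11), $D_{s_k+1}\ge e^{3\gamma's_k/8}$. Proposition 9(c) covers the times between returns.

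*Conclusion.* Along a critical orbit that avoids $T$, the derivative $|\xi_n'(t)|$ also grows exponentially, by (13). By Proposition 2, for almost every $t\in S\setminus X$, each critical point either enters $T$, or is CE with a dense orbit in $\hat{\mathbb C}$.

If $J(f)=\hat{\mathbb C}$, then $T=\emptyset$, so $f_t\in\mathcal E$. If $J(f)\ne\hat{\mathbb C}$, then $f_t$ has an attracting cycle, so no point of $J(f_t)$ has a dense orbit. All critical points then enter $T$, and $f_t\in\mathcal H$.

The annulus $\{\epsilon/4\le|t|\le\epsilon/2\}$ is covered by a bounded number of squares $S$. Since $K$ is arbitrary, (18) shows that the proportion of exceptional parameters in it tends to $0$ as $\epsilon\to0$. Summing over dyadic annuli proves Theorem D. ∎

## 5. Proof of Theorem B and consequences

**Proof of Theorem B.** Let $c\in\mathcal C$ and $v_n=f^{n+1}(c)$. If $\inf_nh(v_n)>0$, then $c$ is CE by Lemma 6. Otherwise choose times $n_k$ at which $h(v_n)$ attains a new minimum $\delta_k\to0$, with $v_{n_k}\to c'\in\mathcal C$. Then $v_0,\dots,v_{n_k}$ is a $\delta_k$-passage to $c'$, and Lemma 4(b) with $M=4$ gives the second hypothesis of Proposition 3. In both cases $L_c\not\equiv0$.

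So Theorem D applies to the line $f+tu$ for every unit vector $u$ outside finitely many complex hyperplanes. Let $Y$ be the complement of $\mathcal H$ or of $\mathcal E$, as appropriate. In polar coordinates, the proportion of the ball $B(f,r)$ occupied by $Y$ is at most a constant times
$$\int_{\|u\|=1}r^{-2}\operatorname{area}\{|t|<r:f+tu\in Y\}\,du.$$
This tends to $0$ as $r\to0$, by dominated convergence. ∎

**Proof of Corollary C.** By Lebesgue's density theorem, the density points of $\mathcal H\cup\mathcal E$ that lie outside this set form a null set. By Theorem B, it contains every summable map outside $\mathcal H\cup\mathcal E$. ∎

**Corollary E.** *Let $\mathcal P$ be the space of monic centred polynomials of degree $d$, or the family $z^d+a$. Every summable $f\in\mathcal P$ is a density point of hyperbolic maps in $\mathcal P$. In the family $z^d+a$, every non-hyperbolic summable parameter is a density point of the complement of the connectedness locus.*

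*Proof.* We show that $L_c$ does not vanish on $T_f\mathcal P$. Follow the proof of Proposition 3 in the standard coordinate. The section $u_z$ is a polynomial of degree at most $d-2$. For $f(w)=w^d+a$ it is invariant under rotation by $2\pi/d$, and hence constant. So $u_z\in T_f\mathcal P$ in both cases.

If $L_c$ vanishes on $T_f\mathcal P$, then (3) holds for the locally integrable function $\phi=\sum a_n/(z-v_n)$. For a large disc $U$ we have $f^{-1}(U)\Subset U$, and (3) gives $\int_U|\phi|\le\int_{f^{-1}(U)}|\phi|$. So $\phi$ vanishes near $\infty$. Thus $\phi\in L^1(\mathbb C)$ and (2) holds, and the rest of the proof of Proposition 3 gives a contradiction.

The first assertion now follows from Theorem D, as in the proof of Theorem B. For a non-hyperbolic summable map $z^d+a$, the only attracting cycle is $\infty$. So entering $T$ means escaping to infinity, which gives the second assertion. ∎
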